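# Quasiisometric embeddings between right-angled Artin groups as a tiling problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bader, Bensaid and Petyt determined when the right-angled Artin group of one cycle embeds quasiisometrically in that of another. We give a necessary and sufficient condition for an arbitrary source graph and any target graph of girth at least five that is not a disjoint union of stars. For stable embeddings we give a criterion for all pairs of finite graphs. We show that an embedding of extension graphs need not imply a quasiisometric embedding of groups, answering a question of those authors. We also prove that quasiisometric embeddability of right-angled Artin groups is undecidable, even in dimension two with a fixed source.

## 1. Introduction

Graphs are simplicial, and $\Gamma,\Lambda$ are always finite. We identify the vertices of $\Gamma$ with the generators of the right-angled Artin group $A_\Gamma$ and of the right-angled Coxeter group $W_\Gamma$. We write $\sim$ for adjacency, $\operatorname{lk}v$ for the set of neighbours of $v$, and $\operatorname{st}v=\{v\}\cup\operatorname{lk}v$.

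The *extension graph* $\Gamma^e$ [KK] has as vertices the conjugates $g\cdot v=gvg^{-1}$. Two distinct vertices are adjacent when they commute. An *embedding* of graphs is an injective map preserving adjacency; its image need not be induced. A quasiisometric embedding is *stable* if it maps the standard geodesics $g\langle v\rangle$ within uniformly bounded Hausdorff distance of standard geodesics.

### Previous results

Bader, Bensaid and Petyt proved the following.

**Cycle theorem** [BBP2, Theorem A]. *For $m,n\ge4$, $A_{C_m}$ embeds quasiisometrically in $A_{C_n}$ if and only if $m=n$ or $m=n+p(n-4)+q(n-2)$ with $p\ge1$, $q\ge0$.*

**Rigidity theorem** [BBP1, Theorem J, Corollary 6.7]. *If $\Gamma$ is triangle-free with all degrees at least two, and $\Lambda$ has girth at least five, then every quasiisometric embedding $A_\Gamma\to A_\Lambda$ is stable.*

They later treated targets that are products of free groups [BBP3], proving converses to Rull's embedding theorem [R]. For triangle-free $\Lambda$, Kim and Koberda [KK] showed that $A_\Gamma$ is a subgroup of $A_\Lambda$ exactly when $\Gamma$ is an induced subgraph of $\Lambda^e$, and Casals-Ruiz [C] showed that this is decidable. Measurable embeddability into square-free targets is also decidable [AGH].

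Two questions are posed in [BBP2]. Under what natural conditions can one construct a quasiisometric embedding from an embedding $\Gamma^e\to\Lambda^e$? Does the existence of an embedding $\Gamma^e\to\Lambda^e$ always suffice?

### New results

A *tile* is an embedding $\phi\colon\Gamma\to\Lambda^e$. Its *shape* is its $A_\Lambda$-orbit. It is *clean at $v$* if $\phi(v)\sim\phi(y)$ implies $v\sim y$. For a map $f$ on $\Gamma^e$, put $f_g(v)=f(g\cdot v)$.

For $w\in W_\Gamma$, let $D(w)=\{v:|wv|<|w|\}$. A *tiling* is a family of tiles $(\phi_w)_{w\in W_\Gamma}$ such that:

- **(T1)** $\phi_w$ and $\phi_{wv}$ agree on $\operatorname{st}v$, for all $w$ and $v$;
- **(T2)** $\phi_w$ is clean at every $v\in D(w)$.

**Theorem A.** *Let $\Lambda$ have girth at least five and not be a disjoint union of stars. For every finite graph $\Gamma$, the following are equivalent.*

1. *$A_\Gamma$ embeds quasiisometrically in $A_\Lambda$.*
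2. *There is an embedding $f\colon\Gamma^e\to\Lambda^e$ whose tiles $f_g$ have finitely many shapes.*
3. *There is a tiling with finitely many shapes.*

Section 7 shows how the cycle theorem for $n\ge5$ arises as a special case.

For $u\in\Lambda^e$, a *$u$-line* is a coset $x\langle t\rangle=\langle u\rangle x$ with $x\cdot t=u$. The *carrier* $N(u)$ is the union of the $u$-lines. A tile $\phi$ is *$R$-close* to $x\in A_\Lambda$ if $d(x,N(\phi(v)))\le R$ for all $v$. Write $\|\cdot\|$ for syllable length.

**Theorem B.** *For arbitrary finite graphs $\Gamma,\Lambda$, the following are equivalent.*

1. *There is a stable quasiisometric embedding $A_\Gamma\to A_\Lambda$.*
2. *There are an embedding $f\colon\Gamma^e\to\Lambda^e$, a map of sets $F\colon A_\Gamma\to A_\Lambda$ and a constant $R$ such that each $F(g\langle v\rangle)$ lies in the $R$-neighbourhood of an $f(g\cdot v)$-line.*
3. *There are a tiling $(\phi_w)$, points $x_w\in A_\Lambda$ and a constant $R$ such that $\phi_w$ is $R$-close to $x_w$ and $\|x_w^{-1}x_{wv}\|\le R$ for all $w,v$.*

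These theorems answer the first question. The map constructed from $f$ need not induce $f$ itself. For targets containing triangles or squares, we characterise only the existence of stable embeddings.

The second question has a negative answer.

**Theorem C.** *There are graphs $\Gamma,\Lambda$ on 15 vertices, of girth five and without leaves, such that $\Gamma^e$ embeds in $\Lambda^e$ but $A_\Gamma$ does not embed quasiisometrically in $A_\Lambda$.*

Finally, the criterion in Theorem A cannot be replaced by a computable one.

**Theorem D.** *There is a fixed graph $\Gamma$ of girth five for which no algorithm decides, given a finite graph $\Lambda$ of girth five, whether $A_\Gamma$ embeds quasiisometrically in $A_\Lambda$.*

Replacing a tile at an unclean vertex abstracts the "gliding" of [BBP2]. The use of high powers of conjugates of generators is as in [KK].

## 2. Preliminaries

We use the standard normal form and centraliser theorems [HM, S], which also apply to infinite graphs.

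A sequence of vertices $(v_1,\dots,v_k)$ is *reduced* if there are no $i<j$ with $v_i=v_j$ and $v_l\sim v_i$ for all $i<l<j$. An expression $g=v_1^{a_1}\cdots v_k^{a_k}$ with nonzero exponents is *reduced* if its vertex sequence is. Reduced expressions exist and are unique up to shuffling commuting syllables; this holds in every graph product. For a reduced expression, $|g|=\sum|a_i|$ and $\|g\|=k$.

Forgetting the exponents in a reduced expression defines $\delta\colon A_\Gamma\to W_\Gamma$, and $\delta(gv^a)\in\{\delta(g),\delta(g)v\}$. Put $D(g)=D(\delta(g))$. This is the set of vertices that can end a reduced expression of $g$. If $D(g)\cap D(h^{-1})=\emptyset$, then reduced expressions of $g$ and $h$ concatenate to a reduced expression.

The centraliser of a nonzero power of $t\in\Lambda$ is $\langle\operatorname{st}t\rangle$. We have
$$
\begin{aligned}
x\cdot t=y\cdot t'&\iff t=t'\text{ and }x^{-1}y\in\langle\operatorname{st}t\rangle,\\
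x\cdot t\sim y\cdot t'&\iff t\sim t'\text{ and }x^{-1}y\in\langle\operatorname{st}t\rangle\langle\operatorname{st}t'\rangle.
\end{aligned}\tag{1}
$$
For given $t,t'$, these conditions depend only on $\delta(x^{-1}y)$. Indeed, an element lies in $\langle S\rangle\langle S'\rangle$ exactly when some reduced expression consists of $S$-syllables followed by $S'$-syllables.

Call $t$ the *type* of $x\cdot t$, and call the induced subgraphs $x\cdot\Lambda$ *chambers*. Every edge lies in a chamber, and $N(u)=\{x:u\in x\cdot\Lambda\}$.

Suppose that $\eta$ maps the vertices of $\Gamma^e$ to a group $G$, sending adjacent vertices to commuting elements. Then there is a unique map $\rho\colon A_\Gamma\to G$ with
$$\rho(1)=1,\qquad \rho(gv^a)=\rho(g)\,\eta(g\cdot v)^a.\tag{2}$$
This holds because the permutations $(k,g)\mapsto(k\,\eta(g\cdot v),gv)$ of $G\times A_\Gamma$ commute for adjacent generators.

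Applying (2) to the indicator function of $u\in\Lambda^e$ gives a *height* $\pi_u\colon A_\Lambda\to\mathbb Z$. It increases at unit speed along $u$-lines and is constant on all other standard geodesics. It is constant on $N(u')$ if $u'\notin\operatorname{st}u$, and takes every value on $N(u')$ otherwise. By (1), the syllables of a reduced expression run along lines of distinct vertices of $\Lambda^e$. Hence $d(x,y)=\sum_u|\pi_u(x)-\pi_u(y)|$.

### Folding

Fix $M\ge2$, and put
$$B=\{x\in A_\Lambda:0\le\pi_u(x)<M\text{ for all }u\}.$$
Let $Y$ be the subgraph of $\Lambda^e$ induced on the union of the chambers $x\cdot\Lambda$ with $x\in B$. Write $[u]$ for the generators of $A_Y$, and define a homomorphism $\iota\colon A_Y\to A_\Lambda$ by $\iota[u]=u^M$.

The next lemma is a form of the standard description of the kernel of the map from $A_\Lambda$ to the graph product of copies of $\mathbb Z/M$.

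**Lemma 1.** *Every $z\in A_\Lambda$ is uniquely $\iota(\kappa(z))\beta(z)$ with $\kappa(z)\in A_Y$ and $\beta(z)\in B$. The map $\kappa$ is 1-Lipschitz. Moreover $\beta(zt^a)=\beta(z)t^b$ for some $b\equiv a\pmod M$ with $|b|<M$.*

*Proof.* Let $t\in\Lambda$ permute $A_Y\times B$ as follows, where $u=x\cdot t$:
$$
(k,x)t=\begin{cases}(k,xt)&\text{if }\pi_u(x)<M-1,\\ (k[u],xt^{1-M})&\text{if }\pi_u(x)=M-1.\end{cases}
$$
If $t'\sim t$, this changes neither the vertex $u'=x\cdot t'$ nor the height $\pi_{u'}$, and $[u]$ commutes with $[u']$. So we obtain a right action of $A_\Lambda$.

The exponents in a reduced expression of $x\in B$ lie in $\{1,\dots,M-1\}$, and $(k,1)x=(k,x)$. Also $(k,x)t^M=(k[x\cdot t],x)$. Thus the action is transitive.

The map $(k,x)\mapsto\iota(k)x$ is equivariant to the regular action, so it is a bijection. The other assertions follow from the formula for the action. ∎

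In particular,
$$d(\beta z,\beta z')\le M\|z^{-1}z'\|.\tag{3}$$
By (1), $\beta_*(z\cdot t)=\beta(z)\cdot t$ is a well-defined adjacency-preserving map $\Lambda^e\to Y$.

**Lemma 2.** *If a tile $\phi$ is $R$-close to $x$ and $M>2R$, then $\beta_*\phi$ is a tile. It is $MR$-close to $\beta(x)$ and clean at the same vertices as $\phi$.*

*Proof.* If $d(z,z')<M$, no exponent in a reduced expression of $z^{-1}z'$ vanishes modulo $M$. Hence $\delta(\beta(z)^{-1}\beta(z'))=\delta(z^{-1}z')$. By (1), $\beta_*$ preserves distinctness and non-adjacency among the vertices $z\cdot t$ with $d(x,z)\le R$. Closeness follows from (3). ∎

### Taut maps

Let $Y$ now be any induced subgraph of $\Lambda^e$. Let $f\colon\Gamma^e\to Y$ be a map for which every $f_g$ is a tile. The *trace from $g$* of a reduced expression $v_1^{a_1}\cdots v_k^{a_k}$ is the sequence
$$\big(f(gv_1^{a_1}\cdots v_i^{a_i}\cdot v_i)\big)_{i=1}^k.$$
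Shuffling the expression shuffles the trace. Call $f$ *taut* if all traces are reduced.

If $f$ is taut, the map $\rho\colon A_\Gamma\to A_Y$ given by (2) with $\eta=[f(\cdot)]$ is an isometric embedding. Indeed, $\rho(g)^{-1}\rho(gh)$ has a reduced expression with the same exponents as $h$.

**Lemma 3.** *If $f$ is not taut, there are $g,h\in A_\Gamma$ with $h\ne1$, and $s,s'\in\Gamma$, such that:*

1. *$f_g(s)=f_{gh}(s')$, and this vertex is adjacent to every term of the trace of $h$ from $g$;*
2. *$D(h^{-1})\cap\operatorname{st}s=\emptyset=D(h)\cap\operatorname{st}s'$.*

*In particular, $f_g$ is unclean at every vertex of $D(h^{-1})$, and $f_{gh}$ is unclean at every vertex of $D(h)$.*

*Proof.* A shortest non-reduced trace comes from a reduced expression $s^ah\,s'^b$, read from some $gs^{-a}$, that satisfies the first assertion. Since $f_g$ is injective, $h\ne1$.

A vertex of $D(h^{-1})$ differs from $s$, because the expression is reduced. If it were adjacent to $s$, we could shuffle its syllable to the front and drop it, obtaining a shorter non-reduced trace. The other end is symmetric. ∎

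## 3. Proof of Theorem B

**(1)⇒(2).** This is [BBP1, Proposition 6.2]; we recall the argument. Heights show that a $u$-line and a $u'$-line are at finite Hausdorff distance only if $u=u'$, and the converse is clear. So a stable embedding $F$ induces an injective map $f$ on vertices with the neighbourhood property in (2).

Let $v\sim v'$, $u=f(g\cdot v)$ and $u'=f(g\cdot v')$. Then $F(g\langle v'\rangle)$, and hence some $u'$-line $\langle u'\rangle z$, lies in a bounded neighbourhood of $N(u)$. The carriers of the vertices $u'^{b}\cdot u$, $b\in\mathbb Z$, therefore all meet a fixed ball about $z$. Two of these vertices coincide, so a nonzero power of $u'$ commutes with $u$. Thus $u\sim u'$.

**(2)⇒(3).** Each $f_g$ is $R$-close to $F(g)$, and $\|F(g)^{-1}F(gv^a)\|\le2R+1$. Let $K$ be the number of vertices of $\Lambda^e$ whose carriers meet a given ball of radius $2R$.

*Claim: for fixed $g,v$, at most $K$ of the tiles $f_{gv^a}$ are unclean at $v$.*

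Put $u=f(g\cdot v)$, and let $\langle u\rangle z$ be the line given by (2). For each such $a$, choose $y_a\notin\operatorname{st}v$ with $u_a=f(gv^a\cdot y_a)\sim u$. The $u_a$ are distinct because $f$ is injective. The carrier $N(u_a)$ comes within $2R$ of $\langle u\rangle z$ and is $u$-invariant. It therefore comes within $2R$ of $z$, proving the claim.

Fix $r$. Choose integers $a_{v,j}$, for $v\in\Gamma$ and $1\le j\le r$, independently and uniformly from $\{1,\dots,n\}$. For $|w|\le r$, define $\alpha(w)\in A_\Gamma$ by giving the $j$th occurrence of $v$ in a reduced word for $w$ the exponent $a_{v,j}$. This is invariant under shuffling.

If $v\in D(w)$, then $\alpha(w)=\alpha(wv)v^a$ with $a$ uniform and independent of $\alpha(wv)$. So $f_{\alpha(w)}$ is unclean at $v$ with probability at most $K/n$. For large $n$, some choice avoids all these finitely many events.

Fix $M>2R$ and put
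$$\phi^r_w=\beta_*f_{\alpha(w)},\qquad x^r_w=\beta(F(\alpha(w))).$$
By Lemma 2, these tiles satisfy (T1) and (T2) on the ball of radius $r$, and $\phi^r_w$ is $MR$-close to $x^r_w$. By equation (3), $d(x^r_w,x^r_{wv})\le M(2R+1)$.

The point $x^r_1$ does not depend on $r$. So for each $w$, the pair $(\phi^r_w,x^r_w)$ takes only finitely many values. A diagonal subsequence gives the required tiling.

**(3)⇒(1).** Fix $M>2R$, put $L=MR$, and apply $\beta_*$ and $\beta$. By Lemma 2 and equation (3), we may assume that $\phi_w$ has image in $Y$, that $x_w\in B$, that $\phi_w$ is $L$-close to $x_w$, and that $d(x_w,x_{wv})\le L$.

Define $f(g\cdot v)=\phi_{\delta(g)}(v)$. By (T1), the right side is unchanged when $g$ is multiplied on the right by a power of a vertex of $\operatorname{st}v$. So $f$ is well defined. By (T2), $f_g$ is clean on $D(g)$.

The map $f$ is taut. Otherwise, take $g,h$ from Lemma 3. Since $f_g$ is unclean on $D(h^{-1})$, we have $D(g)\cap D(h^{-1})=\emptyset$. Hence $\emptyset\ne D(h)\subseteq D(gh)$. This is impossible, because $f_{gh}$ is unclean on $D(h)$.

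Let $\rho\colon A_\Gamma\to A_Y$ be the resulting isometric embedding, and set
$$F(g)=\iota(\rho(g))\,x_{\delta(g)}.$$
Since $\kappa\circ F=\rho$, Lemma 1 gives $d(F(g),F(g'))\ge d(g,g')$.

Fix $g,v$, and write $u=f(g\cdot v)=z\cdot t$ with $d(z,x_{\delta(g)})\le L$. For every $a$, the point
$$F(gv^a)=\iota(\rho(g))\,u^{Ma}x_{\delta(gv^a)}$$
is within $2L$ of $\iota(\rho(g))\,zt^{Ma}$. So $F$ is $(M+4L)$-Lipschitz and stable. ∎

## 4. Proof of Theorem A

From now on $\Lambda$ has girth at least five. Then so does $\Lambda^e$ [KK, Lemma 3.9].

A *rigid tripod* in a graph is a vertex $y$ with three neighbours $y_1,y_2,y_3$ such that each path $y_i,y,y_j$ with $i\ne j$ lies in a pentagon.

**Lemma 4.**

1. *The pointwise stabiliser of a path $u_1,u,u_2$ in $\Lambda^e$ is $\langle u\rangle$.*
2. *If an induced cycle of $\Lambda^e$ lies in no chamber, its length is $m_1+m_2-4$, where $m_1,m_2$ are lengths of cycles of $\Lambda^e$. In particular, every pentagon lies in a chamber.*
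3. *A chamber containing two edges of a rigid tripod of $\Lambda^e$ contains the third.*

*Proof.* (1) We may assume $u\in\Lambda$. Its stabiliser is $\langle u\rangle\times\langle\operatorname{lk}u\rangle$, and the second factor is free. In that factor, $u_1$ and $u_2$ are distinct conjugates of basis elements, so their centralisers meet trivially.

(2) Carriers span convex subcomplexes of the CAT(0) cube complex of $A_\Lambda$. By Helly's property, the cycle $Z$ has vertices $z_1,z_2$ with disjoint carriers. A hyperplane separates these carriers. By the distance formula, the halfspaces are the sets $\{\pi_u\le n\}$ and their complements. So for some $u$, we have $z_1,z_2\notin\operatorname{st}u$, and $\pi_u$ has different constant values on $N(z_1)$ and $N(z_2)$.

Adjacent vertices have intersecting carriers, so both arcs of $Z$ from $z_1$ to $z_2$ meet $\operatorname{st}u$. As $Z$ is induced, this forces $u\notin Z$. Joining $u$ to a neighbour on each arc gives two cycles of total length $|Z|+4$. Finally, pentagons are induced, and $m_1+m_2-4\ge6$.

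(3) By (2) and Helly's property, the tripod lies in a chamber $x\cdot\Lambda$. If $x'\cdot\Lambda$ contains two of its edges, then $x'x^{-1}$ fixes them pointwise. By (1) it is a power of the central vertex, so it fixes the third edge too. ∎

*Proof of Theorem A.* Only finitely many tiles are $R$-close to a given point. So, by Theorem B, a stable embedding gives all three conditions. We show that each condition gives a stable embedding.

Each condition forces $\Gamma$ to have girth at least five. For (2) and (3), this is because a tile exists. For (1), it is [BBP1, Corollary D], which rules out an embedding when the source graph has smaller girth than the target.

Let $\Gamma_0$ be obtained from $\Gamma$ by repeatedly deleting vertices of degree at most one. Each condition passes to $\Gamma_0$.

*Step 1: if $\Gamma_0\neq\emptyset$, then $A_{\Gamma_0}$ embeds stably in $A_\Lambda$.* Under (1), this is the rigidity theorem.

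Under (2) or (3), let $\Psi$ be a finite set of representatives for the shapes that occur. For $\psi\in\Psi$ and $v\in\Gamma_0$, fix a $\psi(v)$-line $\ell_{\psi,v}$. By Lemma 4(1), for each $\psi'\in\Psi$ the set
$$\{c\in A_\Lambda:c\cdot\psi'=\psi\text{ on }\operatorname{st}v\}$$
is empty or a coset $\langle\psi(v)\rangle c_0$. There are finitely many triples $(\psi,\psi',v)$. So there is $R$ such that, whenever $x\cdot\psi$ and $x'\cdot\psi'$ agree on $\operatorname{st}v$, both $x$ and $x'$ lie within $R$ of $x\ell_{\psi,v}$.

Write $f_g=F(g)\cdot\psi_g$, or $\phi_w=x_w\cdot\psi_w$, with $\psi_g,\psi_w\in\Psi$. This gives condition (2) or (3) of Theorem B.

*Step 2: restoring the deleted vertices.* Put $\Delta=\Gamma_0$ if this is nonempty, and $\Delta=\Lambda$ otherwise. We show that $\Gamma$ is an induced subgraph of $\Delta^e$.

Call a vertex of $\Delta^e$ *inner* if its type lies on an edge of $\Delta$ whose two ends have degree at least two. Inner vertices exist, and all vertices of $\Gamma_0$ are inner. An inner vertex $u$ has infinitely many inner neighbours. By the girth bound, every vertex other than $u$ is adjacent to at most one of them.

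Restore the deleted vertices in reverse order. If a vertex has a neighbour already placed at $u$, place it at an inner neighbour of $u$ that is neither equal nor adjacent to any other placed vertex. If it has no placed neighbour, do the same with $u$ an unused inner vertex.

The resulting tile is clean everywhere, so it defines a constant tiling. Theorem B gives a stable embedding $A_\Gamma\to A_\Delta$. If $\Delta=\Gamma_0$, compose with Step 1. ∎

## 5. Proof of Theorem C

Let $\Gamma$ consist of:

- a pentagon $P=(a,b,a',c',c)$;
- two further vertices $v,v'$ and the edges $av$, $a'v'$;
- four paths of length three, with new interior vertices, joining $v$ to $b$, $v$ to $c$, $v'$ to $b$, and $v'$ to $c'$.

Let $\Lambda$ be $\Gamma$ with the edge $vv'$ added. Both graphs have 15 vertices, girth five and no leaves. Both have a symmetry that fixes $b$ and exchanges primed and unprimed letters.

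**There is no quasiisometric embedding.** The graph $\Lambda$ has six pentagons: $P$, $P'=(a,b,a',v',v)$, and one through each added path. From this list, its only rigid tripods are $\operatorname{st}a$ and $\operatorname{st}a'$. These are also rigid in $\Gamma$.

Let $\phi$ be a tile, and let $\bar\phi\colon\Gamma\to\Lambda$ record its types. By Lemma 4(2), $\bar\phi$ sends pentagons to pentagons, and hence rigid tripods to rigid tripods. So $\bar\phi\{a,a'\}=\{a,a'\}$, and $\bar\phi(P)$ is $P$ or $P'$. Accordingly, $\bar\phi\{v,v'\}$ is $\{v,v'\}$ or $\{c,c'\}$. Either pair is an edge of $\Lambda$.

By Lemma 4(3), a chamber containing $\phi(P)$ also contains $\phi(v)$ and $\phi(v')$. Thus $\phi(v)\sim\phi(v')$. No tile is clean at $v$, so there is no tiling, and Theorem A applies.

**A taut map.** Let $U$ be the component of $\Lambda\setminus\operatorname{st}a$ containing $v'$. It consists of $a',c',v'$ and the interiors of the two added paths at $v'$. Let $\alpha\in\operatorname{Aut}(A_\Lambda)$ conjugate the generators in $U$ by $a$ and fix the others. Define $\alpha'$ symmetrically. Writing $\operatorname{ad}_s$ for conjugation by $s$, put
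$$\Phi(v)=\operatorname{ad}_v\alpha,\qquad \Phi(v')=\operatorname{ad}_{v'}\alpha',\qquad \Phi(s)=\operatorname{ad}_s\ \text{ otherwise}.$$

Each $\Phi(s)$ fixes $\operatorname{st}_\Gamma s$ pointwise, and every edge of $\Gamma$ has an end outside $\{v,v'\}$. So $\Phi$ extends to a homomorphism $A_\Gamma\to\operatorname{Aut}(A_\Lambda)$, whose image acts on $\Lambda^e$ preserving types. The formula $f(g\cdot s)=\Phi(g)(s)$ defines an equivariant map $\Gamma^e\to\Lambda^e$, and every $f_g$ is a tile.

Suppose that $f$ is not taut, and apply Lemma 3. By equivariance, take $g=1$. The first vertex of $h$ is adjacent to $s$ in $\Lambda$ but not in $\Gamma$. By symmetry, we may assume that $s=v'$ and that $h$ begins with $v^n$, where $n\ne0$.

Let $y$ be the vertex of the second syllable of $h$, or $y=s'$ if there is none. Then $y\ne v$, and $\Phi(v^n)(y)$ is equal or adjacent to $v'$. Hence $y\in\operatorname{st}_\Lambda v'\setminus\{v\}\subseteq U$, and $\Phi(v^n)(y)=v^na^n\cdot y$. But $\pi_a$ equals $n$ on the carrier of this vertex and $0$ on $N(v')$. These carriers are therefore disjoint, a contradiction.

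**An embedding $\Gamma^e\to(\Lambda^e)^e$.** Let $\rho\colon A_\Gamma\to A_{\Lambda^e}$ be associated with the taut map $f$. The formula
$$\hat f(g\cdot s)=\rho(g)\cdot[f(g\cdot s)]$$
is well defined and preserves adjacency.

Suppose that $\hat f(g\cdot s)=\hat f(gh\cdot s')$, with the representatives of these two vertices chosen to minimise $\|h\|$. By (1), $f_g(s)=f_{gh}(s')=:u$, and the trace of $h$ from $g$ lies in $\operatorname{st}u$. If $h\ne1$, minimality makes $shs'$ a reduced expression, and its trace from $gs^{-1}$ is not reduced. So $h=1$, and then $s=s'$. Thus $\hat f$ is injective.

**An embedding $(\Lambda^e)^e\to\Lambda^e$.** We use the standard device of changing the vertex groups of a graph product. Let $G$ be the graph product over $\Lambda$ of the groups $\langle t,\hat t\rangle\cong\mathbb Z^2$. The assignments $\hat t\mapsto[t]$ and $[x\cdot t]\mapsto x\hat tx^{-1}$, together with the identity on $A_\Lambda$, give inverse isomorphisms between $G$ and $A_{\Lambda^e}\rtimes A_\Lambda$.

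So the vertices of $(\Lambda^e)^e$ are the conjugates $k\cdot\hat t$ with $k\in G$. Every edge has the form $\{k\cdot\hat t_1,k\cdot\hat t_2\}$ with $t_1\sim t_2$. The centraliser of $\hat t$ in $G$ is generated by the vertex groups over $\operatorname{st}t$.

Apply a bijection $\mathbb Z^2\to\mathbb Z$ fixing $0$ to each syllable of a reduced expression. This gives a bijection $j\colon G\to A_\Lambda$ that maps left cosets of vertex groups onto left cosets of the corresponding vertex groups. It therefore does the same for star subgroups. Hence $k\cdot\hat t\mapsto j(k)\cdot t$ is an embedding. Composing it with $\hat f$ proves Theorem C. ∎

## 6. Proof of Theorem D

We will build tilings with the following observation.

**Lemma 5.** *Let $\Theta$ assign a tile to each element of a nonempty set $Q$. Let $r_v\colon Q\to Q$, for $v\in\Gamma$, be maps that commute for adjacent vertices. Suppose that $\Theta(r_vq)$ is always clean at $v$ and agrees with $\Theta(q)$ on $\operatorname{st}v$. Then there is a tiling by tiles in $\Theta(Q)$.*

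*Proof.* Fix $q_0\in Q$. For a reduced word $w=v_1\cdots v_k$, put $\phi_w=\Theta(r_{v_k}\cdots r_{v_1}q_0)$. This is invariant under shuffling, and (T1) and (T2) follow from the hypotheses. ∎

### 6.1. A domino problem

Let $C$ be a pentagon with vertices $s_k$, $k\in\mathbb Z/5$. An instance of the domino problem on $W_C$ consists of a finite set $\Sigma$ and relations $R_k\subseteq\Sigma^2$. A solution is a map $\xi\colon W_C\to\Sigma$ with $(\xi(w),\xi(ws_k))\in R_k$ for all $w,k$. Since $s_k^2=1$, we may assume that each $R_k$ is symmetric.

Solvability is undecidable. Indeed, $W_C$ contains the fundamental group of a closed orientable surface of genus at least two. The domino problem is undecidable for such groups [ABM], and undecidability passes to finitely generated overgroups [BS, Lemma 4.1].

A *card* is a tuple $\tau=(E,\sigma,(\sigma_k)_k)$, where $E$ is a possibly empty clique of $C$ and $(\sigma,\sigma_k)\in R_k$ for all $k$. Its *colours* are
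$$
c_k(\tau)=\begin{cases}(E\cap\operatorname{lk}s_k,\ \sigma,\ \sigma_k)&\text{if }s_k\notin E,\\ (E\cap\operatorname{lk}s_k,\ \sigma_k,\ \sigma)&\text{if }s_k\in E.\end{cases}
$$
We assume that a card exists, since otherwise there is no solution.

**Lemma 6.** *The instance is solvable if and only if there are cards $(\tau_w)_{w\in W_C}$, with cliques $E_w\supseteq D(w)$, such that $c_k(\tau_w)=c_k(\tau_{ws_k})$ for all $w,k$. In that case one can take $E_w=D(w)$.*

*Proof.* Exactly one of $D(w)$ and $D(ws)$ contains $s$, and the two sets agree on $\operatorname{lk}s$. So a solution $\xi$ gives suitable cards $(D(w),\xi(w),(\xi(ws_k))_k)$.

Conversely, let cards be given. We claim that $s\in E_w\setminus D(w)$ implies $w\in\langle\operatorname{lk}s\rangle$. If $w\ne1$, choose $t\in D(w)$. Then $t\sim s$, because $E_w$ is a clique. Matching colours give $s\in E_{wt}\setminus D(wt)$, and the claim follows by induction on $|w|$.

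Consider an edge $\{w,ws_k\}$ of the Cayley graph that avoids the five subgroups $\langle\operatorname{lk}s\rangle$. By the claim, exactly one of its two cliques contains $s_k$. Matching colours then show that the $\sigma$-entries of its two cards are $R_k$-related.

These five subgroups are geodesic lines in a group of exponential growth, so their complement contains arbitrarily large balls. Translating these balls to the identity and using compactness gives a solution. ∎

### 6.2. The graphs

Take copies $X_0,\dots,X_{30}$ of the 1-skeleton of the dodecahedron. Name the vertices of $X_0$ as $s_k,a_k,z_k,e_k$, for $k\in\mathbb Z/5$, with edges
$$s_ks_{k+1},\quad s_ka_k,\quad a_kz_k,\quad z_ka_{k+1},\quad z_ke_k,\quad e_ke_{k+1}.$$
Glue $X_1$ to $X_0$ along the face $(e_0,z_0,a_1,z_1,e_1)$. For $1\le j\le29$, glue $X_{j+1}$ to the face of $X_j$ opposite $X_{j-1}\cap X_j$. The result is our fixed graph $\Gamma$, with 470 vertices.

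Choose ten *ports* $p_k^i$, for $k\in\mathbb Z/5$ and $i\in\{0,1\}$. Place one in each of $X_3,X_6,\dots,X_{30}$, off the gluing faces. Opposite faces are at distance three, so the ports are at distance at least six from each other and from $X_0$. Let $\Gamma^+$ be $\Gamma$ with the ten edges $s_kp_k^i$ added.

A cycle through an added edge has length greater than six. A cycle of $\Gamma$ not contained in one $X_j$ leaves some gluing face on both sides, and so has length at least eight. Hence $\Gamma^+$ has girth five, and its pentagons are exactly the faces of the $X_j$. Each path of length two lies in at most one face.

A *state* is a pair $q=(i,\tau)$, where $i\in\{0,1\}$ and $\tau$ is a card, with clique $E$. It gives each $y\in\Gamma$ a label:

| Vertex $y$ | Label $\ell_y(q)$ |
|---|---|
| $s_k$ | $i$ |
| $a_k$ | $(i,c_k(\tau))$ |
| $z_k$ | $(i,c_k(\tau),c_{k+1}(\tau))$ |
| in $\operatorname{st}_\Gamma p_k^j$ | *off* if $i=j$ and $s_k\in E$; *on* otherwise |
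| any other vertex, called *private* | $q$ |

A private vertex has at most one non-private neighbour. The private vertices span a connected subgraph, because they do so in each $X_j$ and each gluing face contains one.

Put $\theta_q(y)=(y,\ell_y(q))$. Let $\Lambda$ be the union of the graphs $\theta_q(\Gamma)$, together with ten edges joining $(s_k,i)$ to $(p_k^i,\mathit{on})$. This finite graph is computable from the instance. Forgetting labels gives an adjacency-preserving map $\Lambda\to\Gamma^+$. By construction,
$$\theta_{(i,\tau)}\text{ is unclean exactly at the vertices }s_k\text{ and }p_k^i\text{ with }s_k\notin E.\tag{4}$$

**Lemma 7.** *$\Lambda$ has girth five.*

*Proof.* Projection to $\Gamma^+$ excludes triangles. It also shows that a square would contain vertices $(y,\lambda)\ne(y,\lambda')$ with two common neighbours.

Let $(y',\mu)$ be a common neighbour. Each added edge of $\Gamma^+$ has only one lift, so $y'\sim y$ in $\Gamma$. Moreover $\ell_{y'}$ does not determine $\ell_y$. The table leaves three possibilities:

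- $y=a_k$ and $y'=s_k$;
- $y=z_k$ and $y'\in\{a_k,a_{k+1}\}$;
- $y$ is private and $y'$ is its unique non-private neighbour.

In each case $\lambda$ determines $\mu$. So two common neighbours must lie over $a_k$ and $a_{k+1}$, with $y=z_k$. Their labels together determine that of $z_k$, which gives the contradiction $\lambda=\lambda'$. ∎

**Lemma 8.** *Every tile $\Gamma\to\Lambda^e$ has the form $x\cdot(\theta_q\circ\gamma)$, with $x\in A_\Lambda$, $q$ a state and $\gamma\in\operatorname{Aut}\Gamma$.*

*Proof.* Let $\phi$ be a tile.

*Its image lies in one chamber.* By Lemma 4(2), the image of each face lies in a chamber. Suppose that two faces of $X_j$ share an edge $yy'$ and have images in $x\cdot\Lambda$ and $x'\cdot\Lambda$. The stars of $y,y'$ in $X_j$ are rigid tripods, so both chambers contain their images. By Lemma 4(1),
$$x'x^{-1}\in\langle\phi(y)\rangle\cap\langle\phi(y')\rangle=1.$$
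Passing from face to face gives $\phi=x\cdot\psi$ for an embedding $\psi\colon\Gamma\to\Lambda$. Let $\gamma\colon\Gamma\to\Gamma^+$ be the projection of $\psi$.

*Each $X_j$ maps isomorphically onto some $X_l$.* A closed walk of length five in a triangle-free graph is a pentagon. So $\gamma$ maps faces to faces and rigid tripods to rigid tripods.

At a vertex of a gluing face, the two neighbours off that face lie in no common face. So each rigid tripod is a star in a unique $X_l$. Adjacent vertices of $X_j$ give the same $l$, since they share two faces, whereas distinct dodecahedra share at most one. Thus $\gamma\colon X_j\to X_l$ is a covering, and hence an isomorphism.

*The map $\gamma$ is an automorphism of $\Gamma$.* Let $P=X_j\cap X_{j+1}$. If $\gamma X_j\ne\gamma X_{j+1}$, then $\gamma P$ is a gluing face.

Suppose instead that $\gamma X_j=\gamma X_{j+1}$. For each $y\in P$, its two neighbours off $P$ map to the same vertex $y'\notin\gamma P$. They receive different labels, since $\psi$ is injective. So $\ell_{\gamma y}$ does not determine $\ell_{y'}$, and $\gamma P$ has no private vertex. It is therefore $C$ or a face $(s_k,a_k,z_k,a_{k+1},s_{k+1})$. The second case is impossible, because $\ell_{s_k}=\ell_{s_{k-1}}$. Thus $\gamma P=C$.

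We have shown that every gluing face maps to a gluing face or to $C$. If $\gamma P=C$, one of $X_j,X_{j+1}$ has a second gluing face, opposite $P$. That face maps to $(e_0,\dots,e_4)$, which is neither a gluing face nor $C$. This is a contradiction.

So consecutive dodecahedra map to distinct consecutive ones. The two gluing faces of an interior $X_j$ have different images. Hence the induced self-map of the path $0,\dots,30$ is locally injective, and so bijective. Thus $\gamma$ is an automorphism.

*The labels come from one state.* Under $\psi\gamma^{-1}$, adjacent private vertices receive the same label. So all private vertices receive one label $q$. The remaining labels are then forced, along the paths $e_k,z_k,a_k,s_k$ and along paths from private vertices into the stars of ports. Thus $\psi\gamma^{-1}=\theta_q$. ∎

### 6.3. The reduction

By Lemma 8, there are only finitely many shapes. By Theorem A, it remains to show that a tiling exists exactly when the instance is solvable.

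**From a tiling to a solution.** Write $\phi_w=x_w\cdot(\theta_{q_w}\circ\gamma_w)$. By (T1), $\gamma_w$ and $\gamma_{wv}$ agree on $\operatorname{st}v$.

An automorphism of $\Gamma$ fixing $\operatorname{st}v$ pointwise fixes every face through $v$ pointwise. For each $v'\sim v$, it then fixes all but at most one neighbour of $v'$, and hence all of $\operatorname{st}v'$. By connectedness, it is the identity.

So $\gamma_w=\gamma$ is constant. Replacing $\phi_w$ by $\phi_{\gamma^{-1}(w)}\circ\gamma^{-1}$, we may assume that $\gamma=1$.

For $w\in W_C\le W_\Gamma$, let $\tau_w$ be the card of $q_w$. Since $a_k\in\operatorname{st}s_k$, (T1) gives $c_k(\tau_w)=c_k(\tau_{ws_k})$. By (T2) and (4), $D(w)\subseteq E_w$. Lemma 6 gives a solution.

**From a solution to a tiling.** Take cards as in Lemma 6, with $E_w=D(w)$. Put $Q=\{0,1\}\times W_C$ and $\Theta(i,w)=\theta_{(i,\tau_w)}$.

Let $r_y$ fix $(i,w)$ whenever $\Theta(i,w)$ is clean at $y$. By (4), the remaining cases have $y\in\{s_k,p_k^i\}$ with $s_k\notin D(w)$. In these cases, define
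$$r_{s_k}(i,w)=(i,ws_k),\qquad r_{p_k^i}(i,w)=(1-i,1).$$
The new tile is clean at $y$, by (4). It agrees with the old one on $\operatorname{st}y$: in the first case the colours match, and in the second both tiles label the star *on*.

For adjacent $y,y'$, either one of $r_y,r_{y'}$ is the identity, or both vertices lie in $C$. In the latter case the maps commute, because $D(w)$ and $D(wy)$ agree on $\operatorname{lk}y$. Lemma 5 gives a tiling. This proves Theorem D. ∎

## 7. The cycle theorem as a special case

We show how Theorem A specialises to the formula of [BBP2]. Let $\Gamma=C_m$ and $\Lambda=C_n$ with $n\ge5$. Let $S$ be the set of numbers $n+p(n-4)+q(n-2)$ with $p,q\ge0$. Let $S^+$ consist of those having such an expression with $p\ge1$.

**Necessity.** A cycle with a chord has length $m_1+m_2-2$ for two shorter cycles. By Lemma 4(2) and induction, all cycle lengths in $\Lambda^e$ lie in $S$. Also, an induced cycle whose length is not in $S^+$ is a chamber.

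Suppose that a tiling exists, with $m>n$ and $m\notin S^+$. Cutting a tile repeatedly along chords dissects it into chambers. So the two neighbours of a clean vertex have different types. By (T1) and (T2) for $w=v$, the same holds at every vertex $v$ of $\phi_1$.

The number $q$ of cuts in $\phi_1$ satisfies $1\le q<n-4$, since $m\notin S^+$. The cutting chords therefore form a forest, and some vertex meets exactly one of them. Its two neighbours on the cycle have the same type, a contradiction.

**Sufficiency.** For $n=5,6$, each $m\in S^+$ has the form $n+p(n-4)$. An induced $m$-cycle then exists [KK] and gives a constant tiling. So let $n\ge7$.

Suppose that a cycle $Z$ has consecutive vertices $a,x,y,b$ in a chamber $H$, with no chord at $x$ or $y$. Consider two moves.

- **V:** replace the path $x,y,b$ by the complementary arc of $y\cdot H$. This adds $n-4$ to the length.
- **E:** replace the edge $\{x,y\}$ by the complementary arc of $xy\cdot H$. This adds $n-2$.

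The height $\pi_y$ is constant on the carriers of the path $Z\setminus\operatorname{st}y$, and is larger by one on the carriers of new vertices outside $\operatorname{st}y$. So V gives a cycle with no new chord. For E, the same also holds for $\pi_x$. A coincidence or adjacency between a new vertex and a vertex of $Z\setminus\{x,y\}$ would then give a triangle or square. So E gives a cycle whose only new chord is $\{x,y\}$.

Starting from $\Lambda$, perform $p\ge1$ moves V and then $q$ moves E. After the first move, always choose $a,x,y,b$ among the at least $n-3\ge4$ vertices just created. This gives an $m$-cycle $Z$.

Let $x_*$ be the vertex $x$ of the first move. No chord ends at $x_*$ or at its two neighbours on $Z$, and no two chord ends are consecutive on $Z$. The stars in $Z$ of $x_*$ and of all chord ends have the form $(a,x,y\cdot a)$ or $(b,y,x\cdot b)$. They are therefore equivalent under $G=A_\Lambda\rtimes\operatorname{Aut}\Lambda$.

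Let $Q$ be the set of tiles parametrising $G$-translates of $Z$. It has finitely many shapes. If $\phi\in Q$ is clean at $v$, put $r_v\phi=\phi$. Otherwise, choose $r_v\phi\in Q$ that agrees with $\phi$ on $\operatorname{st}v$ and has $v$ in the position of $x_*$. In this case both tiles are clean at the neighbours of $v$, so the maps of adjacent vertices commute. Lemma 5 and Theorem A give the embedding.
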